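\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\tO}{\widetilde{O}}

\begin{document}

\title{The constant term of the random matching cost\\ in dimensions two and three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The squared Wasserstein distance between a sample and its population, or between two samples from one population, is a natural goodness-of-fit statistic. In dimension two, $n$ times its mean grows like $\log n$. It has been conjectured in statistical physics that the next term is a constant which depends on the sample space only through the spectrum of its Laplacian. The best previous bounds that we know of do not show that this term is bounded. We prove the conjecture, for one and for two samples and with a polynomial error bound, on every closed surface and every rectangle. On closed surfaces we allow any smooth positive density. For one sample on a three-dimensional flat torus, we show that the first finite-size correction is an explicit value of the Epstein zeta function. The proof splits the cost into an improvement in fit along one-dimensional sub-models, whose mean is explicit, and a residual, whose mean we show to be determined by the local intensity of the data. As a consequence, the statistic has a null limiting distribution after a centering that is explicit up to one universal constant.
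\end{abstract}

\section{Introduction}

Suppose that $n$ observations are to be compared with a hypothesized distribution, or with a second sample of the same size. One way to measure the dissimilarity is the squared Wasserstein distance $\Psi_n$, the smallest mean squared distance over which mass must be moved to turn one distribution into the other. Under the null hypothesis the population distance is zero, which is the boundary of its range, and the usual first-order theory degenerates. In dimensions two and three the random fluctuations of $\Psi_n$ have order $1/n$, while its mean is much larger. An asymptotic calibration therefore requires $nE\Psi_n$ up to an error $o(1)$.

The study of this mean is known as the random matching problem. As an example, take $k\in\{1,2\}$ uniform samples on a surface of unit area. Ajtai, Koml\'os and Tusn\'ady (1984) found the order $\log n$ on the square. For two samples on the square torus, Caracciolo, Lucibello, Parisi and Sicuro (2014) used a formal linearization and simulations to predict that
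\begin{align}
nE\Psi_n=\frac{k}{4\pi}\log n+\text{constant}+o(1). \label{conj}
\end{align}
Benedetto et al.\ (2021) further predicted that the constant changes from one surface to another exactly as $k$ times the regularized trace of the inverse Laplacian. For two samples on the three-dimensional torus, Caracciolo et al.\ predicted that a multiple of $n^{1/3}$ is followed by a constant given by the Epstein zeta function.

The leading terms are now well understood. Ambrosio, Stra and Trevisan (2019) established the coefficient of $\log n$ in \eqref{conj}, and Ambrosio, Goldman and Trevisan (2022) extended it to non-uniform densities. Goldman and Trevisan (2021) proved that the leading coefficient exists in higher dimensions. For recent work on other powers of the distance, see Huang et al.\ (2026). Less is known about the next term. Ambrosio and Glaudo (2019) bounded it in dimension two by $O\{(\log n\log\log n)^{1/2}\}$. The best bound that we know of is $O(\log\log n)$, obtained on the flat torus by Goldman, Huesmann and Otto (2023). Fluctuations are a separate question. Following Ledoux (2019), they were recently determined for one uniform sample on the torus by Feng and Mordant (2026) and Feng (2026).

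In this work we prove \eqref{conj} and the predicted dependence on the geometry, for one and two samples, on all closed surfaces and all rectangles. We also prove the one-sample form of the three-dimensional prediction. Our decomposition of the cost resembles an idea of Hudson (2023), who analyzed dissimilarity measures at the boundary by writing them as the largest improvement in fit over a collection of one-dimensional sub-models through the null. When the slope along each sub-model is a sample average that is insensitive to nuisance parameters, the improvement is a squared empirical process of order $1/n$. Hudson assumes that the collection is a Donsker class. For the transport cost it is not, so we let the collection grow with $n$ and study the part of the cost that it leaves unexplained. Our main step is to show that the mean of this residual is local: near each point, it depends on the experiment only through the intensity of the data there.

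Section 2 introduces the setting and gives examples. Section 3 describes the sub-models and explains why linearization alone cannot identify the constant. Section 4 states the main results, Section 5 applies them to testing, and Section 6 discusses what remains open. Proofs are in the Supplementary Materials.

\section{Preliminaries}

\subsection{Data structure and target quantity}

Let $M$ be a $d$-dimensional sample space of volume $V$, and let $m=\rho\vol$ be a probability measure on $M$. Let $X_1,\ldots,X_n,Y_1,\ldots,Y_n$ be independent with law $m$, and let $\nu$ be the empirical measure of the $Y_i$. In the one-sample problem ($k=1$) we set $\mu=m$. In the two-sample problem ($k=2$), $\mu$ is the empirical measure of the $X_i$. The statistic of interest is
\begin{align*}
\Psi_n:=W_2^2(\mu,\nu)=\min_\pi\int\dist(x,y)^2\,d\pi(x,y),
\end{align*}
where $\pi$ ranges over couplings of $\mu$ and $\nu$. From now on $\pi$ denotes the optimal coupling, which is almost surely unique (McCann, 2001, for $k=1$; see the proof of Lemma 2 for $k=2$). We always work under one of the following assumptions.
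\begin{itemize}
\item[] \textbf{Assumption A1:} $d=2$ and $k\in\{1,2\}$. Either $M$ is a smooth closed connected Riemannian surface and $\rho$ is smooth and positive, or $M$ is a rectangle and $\rho$ is constant.
\item[] \textbf{Assumption A2:} $d=3$, $k=1$, $M$ is a flat torus, and $\rho$ is constant.
\end{itemize}

Let $\cL=\Delta+\nabla\log\rho\cdot\nabla$, with Neumann conditions on a rectangle. Let $P_s=e^{s\cL}$, let $p_s$ be its kernel with respect to $m$, and write $P_s\nu=\int p_s(\cdot,y)\,d\nu(y)$. Denote the positive eigenvalues of $-\cL$ by $\lambda_1\le\lambda_2\le\cdots$, and put $Z(t)=\sum_je^{-\lambda_jt}/\lambda_j$. The \emph{regularized trace} $\cR$ is the constant in the standard expansions, as $t\to0$,
\begin{align}
Z(t)=-\frac{V}{4\pi}\log t+\cR+O(t^{1/2})\ \text{ under A1},\qquad
Z(t)=\frac{2V}{(4\pi)^{3/2}t^{1/2}}+\cR+O(t)\ \text{ under A2}. \label{trace}
\end{align}

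\subsection{Examples}

The regularized trace is often available in closed form. Below, $\gamma$ is Euler's constant. For a uniform density and $V=1$, the number $\cR+\gamma/(4\pi)$ is the Kronecker mass used by Benedetto et al.\ (2021).

\medskip\noindent\textbf{Example 1: Two-Dimensional Flat Tori}\\
For the uniform law on the torus of unit area with modulus $\omega$, Kronecker's limit formula gives $4\pi\cR=\gamma-\log\{16\pi^2\operatorname{Im}(\omega)|\eta(\omega)|^4\}$, where $\eta$ is Dedekind's function.

\medskip\noindent\textbf{Example 2: Directional Data}\\
For the uniform law on the round sphere of unit area, $4\pi\cR=\gamma-1-\log(4\pi)$.

\medskip\noindent\textbf{Example 3: The Cubic Torus}\\
Under A2, $\cR$ is the value at $s=1$ of the analytic continuation of $\sum_j\lambda_j^{-s}$, an Epstein zeta function. For $\mathbb{R}^3/\mathbb{Z}^3$ it is approximately $-0.2258$.

\section{Linearized approximation of the transport cost}

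Let $v(x,y)$ be the initial velocity of a minimizing geodesic that runs from $x$ to $y$ in unit time. In flat coordinates, $v=y-x$. We measure the goodness-of-fit of a vector field $\theta$ to the optimal displacements by
\begin{align*}
G(\theta):=\int|v(x,y)-\theta(x)|^2\,d\pi(x,y),
\end{align*}
so that $\Psi_n=G(0)$. Consider one-dimensional sub-models $\beta\mapsto\beta\nabla f$ through zero, similar to those of Hudson (2023). The slope of $G$ at $\beta=0$ is $-2\int\nabla f\cdot v\,d\pi$. To first order this equals $-2\int f\,d(\nu-\mu)$, which does not involve the nuisance $\pi$. The best improvement in fit along the sub-model is therefore approximately
\begin{align}
\Big\{\int f\,d(\nu-\mu)\Big\}^2\Big/\int|\nabla f|^2\,dm. \label{ratio}
\end{align}
The supremum of \eqref{ratio} over all $f$ is the linearized cost of Caracciolo et al.\ (2014), and it is infinite. We regularize it by replacing the denominator with $\sum_j\lambda_je^{\lambda_jt}f_j^2$, where the $f_j$ are the coefficients of $f$ in the eigenbasis. The supremum is then attained at
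\begin{align*}
u:=\int\Gamma(\cdot,y)\,d(\nu-\mu)(y),\qquad\Gamma(x,y):=\int_t^\infty\{p_s(x,y)-1\}\,ds,
\end{align*}
and equals $Q:=\int u\,d(\nu-\mu)$. This is the heat regularization of Ambrosio et al.\ (2019). We call $b:=\nabla u$ the \emph{fitted field} and $\cE:=G(b)$ the \emph{residual}.

We take $t=r^2$, where $r$ is within a constant factor of $n^{-1/10}$ under A1 and of $n^{-1/12}$ under A2. We also put
\begin{align*}
h:=n^{-1/d},\qquad\sigma:=n^{-1/2}r^{-d/2},\qquad\tau:=r^2\sigma.
\end{align*}
For large $n$ we have $r\sigma\le h$ and $h^2\le\tau$. The notation $A\lesssim B$ or $A=\tO(B)$ means $|A|\le C(\log n)^CB$. Constants depend only on $(M,m)$ and are uniform over bounded ranges of dilations of $M$.

The mean of the improvement in fit $\Psi_n-\cE$ can be computed from \eqref{trace}. The residual, however, is not negligible. It contains the cost of matching neighboring points, which no linearization describes. Bounds on its size cannot identify a constant term, and so we will compare the residuals of different experiments with each other.

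\section{Residual-corrected expansion of the transport cost}

\subsection{Uniform control of the optimal coupling}

A \emph{potential} is a function $\varphi(x)=\max_{y\in\supp\nu}\{\psi(y)-\dist(x,y)^2/2\}$, with $\int\varphi\,dm=0$, for which the non-negative gap
\begin{align*}
J(x,y):=\tfrac12\dist(x,y)^2+\varphi(x)-\psi(y)
\end{align*}
vanishes on $\supp\pi$. Potentials exist by Kantorovich duality, and we fix a measurable choice. Let $\mathcal{C}=\{(x,y)\in M\times\supp\nu:J(x,y)=0\}$, and let $H$ be the maximum of $\dist(x,y)$ over $\mathcal{C}$. Write $W_\infty(\mu,m)$ for the smallest possible maximal displacement of a coupling. Our first lemma is deterministic.

\begin{lemma}
Let $\mu$ and $\nu$ be any probability measures on $M$, with $\nu$ finitely supported. If $W_\infty(\mu,m)\le\delta$ and $W_\infty(\nu,m)\le\delta$, where $\delta\le1/2$, then every potential satisfies $H\le C\delta\log(1/\delta)$.
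\end{lemma}

In flat space, related bounds follow from the large-scale regularity theory of Goldman, Huesmann and Otto (2021). Our proof is a compactness argument in the spirit of Avellaneda and Lin (1987).

The next lemma shows that $u$ approximates the potential. An event holds \emph{with high probability} if its probability is $1-O(n^{-10})$.

\begin{lemma}
With high probability, $W_\infty(\mu,m)+W_\infty(\nu,m)\lesssim h$, every potential has $H\lesssim h$, and
\begin{align*}
\|b\|_\infty\lesssim r\sigma,\qquad\|\nabla^2u\|_\infty\lesssim\sigma.
\end{align*}
Moreover, $w:=\varphi-u$ satisfies $\sup_zE\,w(z)^2\lesssim\tau^2$. If $k=1$, then $\|w\|_\infty\lesssim\tau$ with high probability.
\end{lemma}

\begin{lemma}
$E\Psi_n=E\cE+kn^{-1}\{2Z(t)-Z(2t)\}+\tO(h^2\sigma)$.
\end{lemma}

We now localize the residual. Let $\chi$ be the probability density on the unit ball of $\mathbb{R}^d$ proportional to $\exp\{-1/(1-|x|^2)\}$. For $z\in M$, a small radius $R\ge r$, and a measure $\tilde\pi$ on pairs, define
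\begin{align*}
\chi_z(x):=\frac{\chi\{v(z,x)/R\}}{\rho(z)R^d},\qquad
\cE_z(\tilde\pi):=\int\chi_z(x)\,|v(x,y)-b(x)|^2\,d\tilde\pi(x,y),\qquad\cE_z:=\cE_z(\pi).
\end{align*}
On a flat torus with constant density, $E\cE_z=E\cE$ by translation invariance.

\begin{lemma}
Suppose that the event of Lemma 2 holds. Let $\tilde\pi$ be a measure on $M\times\supp\nu$ with displacements $\tO(h)$ and marginals $\tilde\mu,\tilde\nu$, where $\int\chi_z\,d\tilde\mu\le C$. With $g=\psi-u$ and $f=w-|b|^2/2$,
\begin{align}
\tfrac12\{\cE_z(\tilde\pi)-\cE_z\}={}&\int\chi_z(x)J(x,y)\,d\tilde\pi+\int\chi_zg\,d(\tilde\nu-\nu)-\int\chi_zf\,d(\tilde\mu-\mu)\nonumber\\
&+\int\{\chi_z(x)-\chi_z(y)\}g(y)\,d(\tilde\pi-\pi)+\tO(h^2\sigma). \label{compare}
\end{align}
\end{lemma}

The first term in \eqref{compare} is non-negative, and the other integrals are small because $w$ is small. Thus $\pi$ nearly minimizes the local residual among all couplings that have the right marginals near $z$. We will build such a competitor from the optimal coupling of a different experiment.

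\subsection{Asymptotic expansion of the mean}

\noindent\textbf{Case 1: Dimension two}

\begin{theorem}
There are universal constants $\kappa_1$ and $\kappa_2$ such that, under Assumption A1,
\begin{align*}
nE\Psi_n=\frac{k}{4\pi}\int_M\log(n\rho)\,d\vol+\kappa_kV+k\cR+O(n^{-1/41}).
\end{align*}
\end{theorem}

For $\rho=1$ this is \eqref{conj}, with constant $\kappa_k+k\cR$. In particular, the difference between the values of $nE\Psi_n$ on two such spaces converges to $k$ times the difference between their Kronecker masses, as Benedetto et al.\ (2021) predicted.

The obstacle to locality is that distant observations create a drift as large as the spacing between points, and such a drift changes the matching. We remove it by translating one sample inside a small window, by a vector that depends only on the counts in the window and the data outside it.

\medskip\noindent\textbf{Case 2: Dimension three}

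\begin{theorem}
There is a universal constant $\kappa_*$ such that, under Assumption A2,
\begin{align*}
nE\Psi_n=\kappa_*V^{2/3}n^{1/3}+\cR+O(n^{-1/25}).
\end{align*}
\end{theorem}

Here the constant term is fully explicit. It is a fraction of order $n^{-1/3}$ of the leading term, comparable to the cost of a single layer of points on the boundary of a window. A crude bound on the last integral in \eqref{compare} is therefore insufficient. We absorb that integral into the gap term by a stability inequality, of the kind studied by Berman (2021) and Delalande and M\'erigot (2023).

\section{Construction of tests}

Let $c_n$ denote the right side of the expansion in Theorem 1 or Theorem 2, without its remainder.

\begin{theorem}
Under Assumption A1 or A2, $n\Psi_n-c_n$ converges weakly to $k\sum_j(\xi_j^2-1)/\lambda_j$, where the $\xi_j$ are independent standard normal variables.
\end{theorem}

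The limiting variable was identified by Ledoux (2019) for the linearized cost, and Feng and Mordant (2026) treat the fluctuations of one uniform sample on the torus. The main point of Theorem 3 is the centering. The test that rejects a specified $m$ when $n\Psi_n-c_n$ exceeds the $1-\alpha$ quantile of the limit has asymptotic level $\alpha$. It requires only the density $\rho$, the spectrum of $\cL$, and one constant that is the same for all null hypotheses.

\section{Discussion}

We have shown that, at order $1/n$, the global geometry affects the mean transport cost only through the improvement in fit along smooth sub-models. Several questions remain. We do not compute $\kappa_1$, $\kappa_2$ or $\kappa_*$, and we have not optimized the error exponents, which are too small to say much at practical sample sizes. Domains with curved boundaries are not covered. We also do not settle the two-sample prediction in dimension three, because our stability inequality uses that $\mu$ has a bounded density, nor the predictions in higher dimensions.

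\section*{References}
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{2pt}
Ajtai, M., Koml\'os, J. and Tusn\'ady, G. (1984). On optimal matchings. \emph{Combinatorica} 4.

Ambrosio, L. and Glaudo, F. (2019). Finer estimates on the 2-dimensional matching problem. \emph{J. \'Ec. polytech. Math.} 6.

Ambrosio, L., Goldman, M. and Trevisan, D. (2022). On the quadratic random matching problem in two-dimensional domains. \emph{Electron. J. Probab.} 27.

Ambrosio, L., Stra, F. and Trevisan, D. (2019). A PDE approach to a 2-dimensional matching problem. \emph{Probab. Theory Related Fields} 173.

Avellaneda, M. and Lin, F.-H. (1987). Compactness methods in the theory of homogenization. \emph{Comm. Pure Appl. Math.} 40.

Barbour, A. D. and Hall, P. (1984). On the rate of Poisson convergence. \emph{Math. Proc. Cambridge Philos. Soc.} 95.

Benedetto, D., Caglioti, E., Caracciolo, S., D'Achille, M., Sicuro, G. and Sportiello, A. (2021). Random assignment problems on 2d manifolds. \emph{J. Stat. Phys.} 183.

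Berline, N., Getzler, E. and Vergne, M. (1992). \emph{Heat Kernels and Dirac Operators}. Springer.

Berman, R. J. (2021). Convergence rates for discretized Monge--Amp\`ere equations and quantitative stability of optimal transport. \emph{Found. Comput. Math.} 21.

Caracciolo, S., Lucibello, C., Parisi, G. and Sicuro, G. (2014). Scaling hypothesis for the Euclidean bipartite matching problem. \emph{Phys. Rev. E} 90, 012118.

del Barrio, E. and Loubes, J.-M. (2019). Central limit theorems for empirical transportation cost in general dimension. \emph{Ann. Probab.} 47.

Delalande, A. and M\'erigot, Q. (2023). Quantitative stability of optimal transport maps under variations of the target measure. \emph{Duke Math. J.} 172.

Evans, L. C. and Gariepy, R. F. (1992). \emph{Measure Theory and Fine Properties of Functions}. CRC Press.

Feng, S. (2026). Fluctuations of the quadratic matching cost on the flat torus: dimensions five and higher. arXiv:2610.14304.

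Feng, S. and Mordant, G. (2026). Fluctuations of the quadratic matching cost on the flat torus: dimensions two, three and four. arXiv:2609.26597.

Figalli, A. (2017). \emph{The Monge--Amp\`ere Equation and Its Applications}. European Mathematical Society.

Garc\'ia Trillos, N., Gerlach, M., Hein, M. and Slep\v{c}ev, D. (2020). Error estimates for spectral convergence of the graph Laplacian on random geometric graphs toward the Laplace--Beltrami operator. \emph{Found. Comput. Math.} 20.

Garc\'ia Trillos, N. and Slep\v{c}ev, D. (2015). On the rate of convergence of empirical measures in $\infty$-transportation distance. \emph{Canad. J. Math.} 67.

Goldman, M., Huesmann, M. and Otto, F. (2021). Quantitative linearization results for the Monge--Amp\`ere equation. \emph{Comm. Pure Appl. Math.} 74.

Goldman, M., Huesmann, M. and Otto, F. (2023). Almost sharp rates of convergence for the average cost and displacement in the optimal matching problem. arXiv preprint.

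Goldman, M. and Trevisan, D. (2021). Convergence of asymptotic costs for random Euclidean matching problems. \emph{Probab. Math. Phys.} 2.

Huang, W., Wang, R., Wu, Y. and Meng, D. (2026). Exact endpoint asymptotics and almost-sure limits for uniform empirical measures in two dimensions. arXiv:2610.21070.

Hudson, A. (2023). Nonparametric inference on non-negative dissimilarity measures at the boundary of the parameter space. arXiv:2306.07492.

Ledoux, M. (2019). A fluctuation result in dual Sobolev norm for the optimal matching problem. Preprint.

Leonard, H. B. (1983). Elicitation of honest preferences for the assignment of individuals to positions. \emph{J. Polit. Econ.} 91.

McCann, R. J. (2001). Polar factorization of maps on Riemannian manifolds. \emph{Geom. Funct. Anal.} 11.
\par}

\newpage
\section*{\centering Supplementary Materials}

\section*{S1 Standard Facts}

Every random variable whose expectation we take is bounded by $Cn^2$. Events of probability $O(n^{-10})$ are therefore negligible, and we discard them without comment.

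\paragraph{Heat kernels.} On a closed manifold, the short-time expansion of the heat kernel (Berline et al., 1992, Theorem 2.30) gives
\begin{align}
|\nabla_x^jp_s(x,y)|\le Cs^{-(d+j)/2}\{1+\dist(x,y)/s^{1/2}\}^{-10},\qquad0<s\le1,\quad j=0,1,2. \label{heat}
\end{align}
It also gives, near the diagonal and with a remainder that is bounded in $C^1$,
\begin{align}
p_s(x,y)=(4\pi s)^{-d/2}e^{-\dist(x,y)^2/(4s)}A(s,x,y)+O(1), \label{param}
\end{align}
where $A$ is smooth up to $s=0$ and $A(0,x,x)=1/\rho(x)$. For $s\ge1$, $p_s-1$ and its derivatives decay exponentially. Hence
\begin{align}
\|\nabla^jP_sF\|_\infty\le Cs^{-j/2}e^{-s/C}\|F\|_\infty\quad(j=1,2),\qquad
\|F-P_sF\|_\infty\le Cs^{1/2}\operatorname{Lip}(F). \label{smooth}
\end{align}
Integration in $s$ gives $\|\Gamma\|_\infty\le C/r$ and, for $d=2$,
\begin{align}
|\nabla_x^j\Gamma(x,y)|\le C\{\dist(x,y)+r\}^{-j},\qquad j=1,2. \label{green}
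\end{align}
Let $\delta$ be as in Lemma 1, let $\max(H,\delta)^2\le s\le1$, and put $\zeta=p_s(\cdot,z)$. By \eqref{heat}, the supremum of $|\nabla^j\zeta|$ over $B(x,3s^{1/2})$ has $m$-integral at most $Cs^{-j/2}$. Taylor expansion along geodesics then yields
\begin{align}
|P_s(\nu-\mu)(z)|\le\frac{C\delta}{s^{1/2}},\qquad
\Big|\int\nabla\zeta(x)\cdot v(x,y)\,d\pi-P_s(\nu-\mu)(z)\Big|\le\frac{CH^2}{s}. \label{taylor}
\end{align}

\paragraph{Potentials.} If $\varphi$ is differentiable at $x$ and $(x,y)\in\mathcal{C}$, then $\nabla\varphi(x)=v(x,y)$. Thus $\varphi$ is $H$-Lipschitz. We have $\psi(y)=\min_x\{\varphi(x)+\dist(x,y)^2/2\}$ on $\supp\nu$, and we extend $\psi$ to $M$ by this formula. Then $\varphi-H^2/2\le\psi\le\varphi$, and on a flat torus $\psi$ is $H$-Lipschitz.

On a closed manifold, $F=\varphi+C|x|^2$ is convex in each chart of a fixed finite atlas. Let $\omega_\beta(x)$ be the diameter, in such a chart, of the set of subgradients of $\varphi$ on $B(x,\beta)$. For small $\beta$,
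\begin{align}
\int_{B(z,L)}\omega_\beta\,dm\le C\beta L^d\qquad\text{whenever }\max(\beta,H)\le L\le1. \label{osc}
\end{align}
Indeed, for any affine $l$, the subgradients of $F-l$ on a ball of radius $\beta$ are at most $C/\beta$ times the average of $|F-l|$ on the doubled ball (Evans and Gariepy, 1992, Section 6.3). Two applications of Poincar\'e's inequality, with $|D^2F|\le\Delta F$ as measures, give $\omega_\beta(x)\le C\beta^{1-d}\Delta F\{B(x,C\beta)\}+C\beta$. Integration by parts against a cutoff shows that $\Delta F$ has mass at most $C(L^d+HL^{d-1})$ on a ball of radius $L$. Fubini's theorem gives \eqref{osc}.

\paragraph{Rectangles.} Four reflected copies of a rectangle form a flat torus. The Neumann kernel is the average of the four reflected torus kernels, so \eqref{heat} and \eqref{smooth}--\eqref{taylor} remain valid. The reflection of an optimal coupling is optimal on the torus, and the even extension of a potential is a potential. It therefore suffices to prove Lemma 1 on closed manifolds.

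\paragraph{Two cited results.} First, with high probability, $W_\infty(\nu,m)\le Cn^{-1/d}\log n$. This follows from Theorem 2 of Garc\'ia Trillos et al.\ (2020) for closed manifolds, and from Theorem 1.1 of Garc\'ia Trillos and Slep\v{c}ev (2015) for rectangles. Second, a convex $\Phi:\mathbb{R}^d\to\mathbb{R}$ with $|\partial\Phi(B)|=|B|$ for all Borel sets $B$ is a quadratic polynomial. This is the J\"orgens--Calabi--Pogorelov theorem for Alexandrov solutions (see Figalli, 2017, Chapter 4).

\section*{S2 Proofs of Theoretical Results}

The lemmas are proved last, and their proofs do not use the theorems.

\subsubsection*{Proof of Theorem 1}

Put $\epsilon=n^{-1/40}$, $\ell=\epsilon^2$, $R=\epsilon^3$ and $r=\epsilon^4$. Then $h=\epsilon^{20}$, $\sigma=h/r$ and $\tau=hr$. Consider two experiments satisfying A1, with the same $k$, $r$ and $R$, and with sample sizes $n$ and $n'\in[n/2,2n]$. Primes refer to the second experiment. Choose $z\in M$ and $z'\in M'$ with
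\begin{align*}
n\rho(z)=n'\rho'(z')=:\Lambda.
\end{align*}
In a rectangle, we require the chosen point to be at distance at least $\epsilon$ from the boundary. Steps 1--3 show that
\begin{align}
|E\cE_z-E\cE'_{z'}|\lesssim h^2\epsilon. \label{local}
\end{align}

\medskip\noindent\textbf{Step 1: Coordinates.} Take normal coordinates at $z$, in which $m$ has some density $\varrho$, and replace $x_1$ by $\int_0^{x_1}\varrho(s,x_2)\,ds/\rho(z)$. In the new chart $m$ has constant density $\rho(z)$, and the metric is $I+O(|x|)$ with bounded derivatives. Do the same at $z'$, and identify the two copies of the square $U=[-\ell,\ell)^2$.

Let $K(x,y)$ be the coordinate vector of $\rho(z)\nabla_x\Gamma(x,y)$. Then $\int K(x,y)\,dm(y)=0$ and
\begin{align}
b(x)=\Lambda^{-1}\sum_{i=1}^n\{K(x,Y_i)-K(x,X_i)\}. \label{field}
\end{align}
Here and below, terms involving $X_i$ are omitted when $k=1$. Define
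\begin{align*}
K_0(x)=\int_t^\infty\nabla\{(4\pi s)^{-1}e^{-|x|^2/(4s)}\}\,ds,
\end{align*}
which satisfies $|\nabla^jK_0(x)|\le C(|x|+r)^{-1-j}$ for $j=0,1$. We claim that
\begin{align}
|K(x,y)-K_0(x-y)|\lesssim\frac{\epsilon}{|x-y|+r},\qquad x,y\in U. \label{kernel}
\end{align}
On $U$ we have $\dist^2=|x-y|^2\{1+O(\ell)\}$, $\nabla_x\dist^2=2(x-y)+O(\ell|x-y|)$, and $\rho(z)A=1+O(\ell+s)$. By \eqref{param}, the integrands defining $K$ and $K_0$ differ for $s\le1$ by at most
\begin{align*}
C(\ell s^{-3/2}+s^{-1})e^{-|x-y|^2/(Cs)}+C.
\end{align*}
Times $s\ge1$ contribute $O(1)$. This proves \eqref{kernel} on a closed surface. On a rectangle, the three reflected terms add $O(1/\epsilon)=O(\epsilon/\ell)$ by \eqref{green}, so \eqref{kernel} again holds. The same bound holds for $K'$.

\medskip\noindent\textbf{Step 2: Coupling.} The number of points of each sample in $U$ is binomial, with mean $4\ell^2\Lambda$ and success probability $O(\ell^2)$. A binomial law differs in total variation from the Poisson law with the same mean by at most its success probability (Barbour and Hall, 1984). We can thus couple the counts so that they agree in the two experiments with probability $1-O(\ell^2)$. Next draw the points outside $U$. Let $\mathcal{F}$ be the information drawn so far, and define
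\begin{align*}
\bar b=E(b\mid\mathcal{F}),\qquad\bar b'=E(b'\mid\mathcal{F}),\qquad a=\bar b'(0)-\bar b(0).
\end{align*}
If the counts agree, draw the remaining points of the first experiment uniformly in $U$, and set
\begin{align*}
X_i'=X_i,\qquad Y_i'=Y_i+a\pmod{2\ell\mathbb{Z}^2}.
\end{align*}
Otherwise draw all remaining points independently. Since $a$ is $\mathcal{F}$-measurable and translations modulo $2\ell\mathbb{Z}^2$ preserve the uniform law on $U$, each experiment has the correct distribution.

The field $\bar b$ is given by \eqref{field} with $K$ replaced by the kernel $\bar K$ that equals $K$ for $y\notin U$ and equals the average of $K(x,\cdot)$ over $U$ for $y\in U$. This kernel has $m$-mean zero in $y$. For $|x|\le5R$, \eqref{green} gives
\begin{align*}
|\bar K(0,y)|\lesssim\{\dist(z,y)+\ell\}^{-1},\qquad|\bar K(x,y)-\bar K(0,y)|\lesssim R\{\dist(z,y)+\ell\}^{-2}.
\end{align*}
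The $L_2(m)$ norms of these two functions are $\tO(1)$ and $\tO(R/\ell)$. All kernels here are bounded by $C/r$ and are $C/r^2$-Lipschitz in $x$, and $1/(nr)\le h\epsilon$. Bernstein's inequality and a union bound over a grid of mesh $n^{-1}$ show that, with high probability,
\begin{align*}
|a|\lesssim h,\qquad\sup_{|x|\le5R}\big\{|\bar b(x)-\bar b(0)|+|\bar b'(x)-\bar b'(0)|\big\}\lesssim h\epsilon,
\end{align*}
and the counts are at most $Cn\ell^2$.

Condition on $\mathcal{F}$, and suppose that these bounds hold and the counts agree. For $|x|\le5R$, the vector $(b'-\bar b')(x)-(b-\bar b)(x)$ is a sum of independent centered terms of size $O\{1/(nr)\}$. With $y+a$ read modulo $2\ell\mathbb{Z}^2$, its variance is at most
\begin{align*}
\frac Cn\int_U\big\{|K'(x,y+a)-K(x,y)|^2+|K'(x,y)-K(x,y)|^2\big\}\,dy\lesssim\frac1n\Big(\epsilon^2+\frac{|a|^2}{r^2}+\frac{|a|}{\ell}\Big)\lesssim h^2\epsilon^2.
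\end{align*}
The three terms come from \eqref{kernel}, from the bound on $\nabla K_0$, and from the strip of area $O(|a|\ell)$ in which the translation wraps around and the kernels are $O(1/\ell)$. We apply Bernstein's inequality again. Outside an event of probability $O(\ell^2)$, the counts agree, $|a|\lesssim h$, and
\begin{align}
\sup_{|x|\le5R}|b'(x)-b(x)-a|\lesssim h\epsilon. \label{shift}
\end{align}

\medskip\noindent\textbf{Step 3: Comparison.} Work on this event and on the event of Lemma 2 for both experiments. Restrict $(n'/n)\pi'$ to $|x|\le4R$, and let $\tilde\pi$ be its image under $(x,y)\mapsto(x,y-a)$. Its displacements are $\tO(h)$, and its marginals agree with $\mu$ and $\nu$ on $\{|x|\le3R\}$.

In either chart, for the pairs in question, $v(x,y)=y-x+\tO(h^2)$ and the metric is $I+O(R)$. The weights $\rho(z)\chi_z$ and $\rho'(z')\chi'_{z'}$ both equal $R^{-2}\{\chi(x/R)+O(R)\}$, and the window has mass $O(R^2)$. Together with \eqref{shift}, this gives
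\begin{align*}
\cE_z(\tilde\pi)=\cE'_{z'}+\tO(h^2\epsilon).
\end{align*}

In \eqref{compare}, the first term is non-negative and the next two vanish. The fourth is at most $\tO(hR^{-3})\int_{|y|\le3R}|g|\,d\nu$ in absolute value. Now $g=w+\tO(h^2)$, $\operatorname{Lip}(w)\lesssim h$ and $W_\infty(\nu,m)\lesssim h$. Hence
\begin{align*}
\int_{|y|\le3R}|g|\,d\nu\le\int_{|y|\le4R}|w|\,dm+\tO(h^2R^2),
\end{align*}
and the right side has mean $\tO(R^2hr)$ by Lemma 2. The fourth term therefore contributes $\tO(h^2r/R)=\tO(h^2\epsilon)$ in expectation.

Since $\cE_z\lesssim h^2$ with high probability, the exceptional event of Step 2 contributes $\tO(h^2\ell^2)$. We conclude that $E\cE_z\le E\cE'_{z'}+\tO(h^2\epsilon)$. Exchanging the two experiments proves \eqref{local}.

\medskip\noindent\textbf{Step 4: Identification of the constant.} For the uniform law on the unit square torus, with regularized trace $\cR_0$, define
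\begin{align*}
\kappa(n):=nE\Psi_n-\frac k{4\pi}\log n-k\cR_0.
\end{align*}
Dilating this torus to area $V'$ multiplies the cost by $V'$ and changes the regularized trace to $V'\{\cR_0+(\log V')/(4\pi)\}$. By \eqref{trace}, Lemma 3 reads, for any space satisfying A1,
\begin{align}
nE\Psi_n=nE\cE-\frac{kV}{4\pi}\log(t/2)+k\cR+\tO(\epsilon). \label{split}
\end{align}
For the square torus of area $V'$, with $n'$ points and $\Lambda=n'/V'$, it follows that
\begin{align}
\Lambda E\cE'_{z'}=\kappa(n')+\frac k{4\pi}\log(\Lambda t/2)+\tO(\epsilon). \label{reference}
\end{align}
Apply \eqref{local} to the unit torus with $n$ points and the torus of area $n'/n$ with $n'$ points, where $n\le n'\le2n$. By \eqref{reference}, $|\kappa(n)-\kappa(n')|\lesssim n^{-1/40}$. Summing over dyadic scales shows that $\kappa(n)$ has a limit $\kappa_k$, and that $\kappa(n)=\kappa_k+\tO(\epsilon)$.

For general $(M,m)$, apply \eqref{local} with $n'=n$ and with $M'$ the square torus of area $1/\rho(z)$. Uniformly in $z$,
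\begin{align}
n\rho(z)E\cE_z=\kappa_k+\frac k{4\pi}\log\{n\rho(z)t/2\}+\tO(\epsilon). \label{pointwise}
\end{align}
Since $\int\chi_z(x)\,dm(z)=1+O(R)$, we have $E\cE=\int E\cE_z\,dm(z)+\tO(h^2\epsilon)$. On a rectangle, points within $2\epsilon$ of the boundary contribute $\tO(h^2\epsilon)$ to either side and may be ignored. Integrating \eqref{pointwise} against $\vol$ and substituting into \eqref{split} completes the proof. \qed

\subsubsection*{Proof of Theorem 2}

Take $r=n^{-1/12}$, so that $\sigma=n^{-3/8}$, $\tau=n^{-13/24}$, and $h^2\sigma=\tau n^{-1/2}=n^{-25/24}$. Consider two flat tori with $n/V=n'/V'$ and $n'\in[n/2,2n]$. We first show that
\begin{align}
|E\cE-E\cE'|\lesssim n^{-25/24}. \label{local3}
\end{align}
Let $R$ be a constant smaller than one tenth of both injectivity radii. Identify balls $B_{4R}$ in the two tori, centered at $z=0$.

\medskip\noindent\textbf{Step 1: The competitor.} The two numbers of observations in $B_{4R}$ are binomial with the same mean, so with high probability they differ by $\tO(n^{1/2})$. Generate the observations in this ball as initial segments of one independent uniform sequence. All but $\tO(n^{1/2})$ of them are then common to both experiments. Work also on the event of Lemma 2 for both.

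Define $S(x)=x+b'(x)-b(x)$ on $B_{3R}$. We have $|S(x)-x|\lesssim r\sigma$ and $|DS-I|\lesssim\sigma$, so $S$ is injective and its image contains $B_{2R}$. Since $\nabla\cdot b=1-P_t\nu$,
\begin{align*}
\det DS=1+P_t\nu-P_t'\nu'+\tO(\sigma^2).
\end{align*}
Both $P_t\nu$ and $P_t'\nu'$ are sums of periodized Gaussian densities with weight $V/n$. The common observations cancel, and points and periodic images outside $B_{4R}$ contribute an exponentially small amount on $B_{3R}$. Therefore $\int_{B_{3R}}|\det DS-1|\,dx\lesssim n^{-1/2}$.

Restrict $(n'/n)\pi'$ to pairs with $x\in B_{3R}$ and $y$ a common observation, and let $\tilde\pi$ be its image under $(x,y)\mapsto(Sx,y)$. Then $\tilde\mu\le2m$, and on $B_{2R}$ both $\tilde\mu-m$ and $\tilde\nu-\nu$ have total variation $\tO(n^{-1/2})$. Moreover,
\begin{align*}
y-Sx-b(Sx)=y-x-b'(x)+\tO(h\sigma),\qquad\chi_z(Sx)=\chi_z(x)+\tO(\sigma).
\end{align*}
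It follows that $\cE_z(\tilde\pi)\le\cE_z'+\tO(h^2\sigma)$.

\medskip\noindent\textbf{Step 2: The cutoff term.} Since $|f|+|g|\lesssim\tau$, the second and third terms in \eqref{compare} are $\tO(\tau n^{-1/2})$. Up to an error $\tO(\tau h^2)$, the fourth is $\int q\,d(\tilde\pi-\pi)$, where
\begin{align*}
q(x,y)=-g(y)\,\nabla\chi_z(x)\cdot(y-x).
\end{align*}
Our bump function satisfies $|\nabla\chi_z|\lesssim\chi_z+n^{-1}$, as is seen by treating separately the points where $1-|x/R|^2\le1/(2\log n)$. Also $\operatorname{Lip}(g)\lesssim h$. For $|y-x|\lesssim h$, the function $q(x,\cdot)$ is thus Lipschitz with constant at most $\beta\{\chi_z(x)+n^{-1}\}$, where $\beta=\tO(\tau)$ is deterministic. The coupling $\pi$ is induced by the map $Tx=x+\nabla\varphi(x)$. Replacing $q(x,y)$ by $q(x,Tx)$, and then $\tilde\mu$ by $m$, gives
\begin{align}
\int q\,d(\tilde\pi-\pi)\ge-\beta\int\chi_z(x)|y-Tx|\,d\tilde\pi-\tO(\tau n^{-1/2}). \label{cutoff}
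\end{align}

To absorb this loss, we examine the gap along a one-dimensional path. For almost every $x$ and every unit vector $e$,
\begin{align*}
0\le J(x+\beta e,y)\le J(x,y)-\beta e\cdot(y-Tx)+\beta^2/2+\beta\omega_\beta(x).
\end{align*}
Choose $e$ in the direction of $y-Tx$ and integrate. By \eqref{osc} and $\tilde\mu\le2m$,
\begin{align}
\int\chi_zJ\,d\tilde\pi\ge\beta\int\chi_z(x)|y-Tx|\,d\tilde\pi-C\beta^2. \label{stable}
\end{align}
Combining \eqref{compare}, \eqref{cutoff} and \eqref{stable} with Step 1 yields $\cE_z\le\cE_z'+\tO(n^{-25/24})$. Taking expectations and exchanging the experiments proves \eqref{local3}.

\medskip\noindent\textbf{Step 3: Conclusion.} Put $\alpha(M,n)=E\Psi_n-\cR/n$. In Lemma 3, the term of order $t^{-1/2}/n$ depends on the experiment only through $V/n$. Hence \eqref{trace} and \eqref{local3} give
\begin{align}
|\alpha(M,n)-\alpha(M',n')|\lesssim n^{-25/24}. \label{alpha}
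\end{align}
Dilating a torus by a factor $c$ multiplies both $\Psi_n$ and $\cR$ by $c^2$. Let $M_0$ be the unit cubic torus, and let $M'$ be its dilation to volume $n'/n$. For $n\le n'\le2n$, we obtain
\begin{align*}
|n^{2/3}\alpha(M_0,n)-(n')^{2/3}\alpha(M_0,n')|\lesssim n^{-3/8}.
\end{align*}
Dyadic summation gives $n^{2/3}\alpha(M_0,n)=\kappa_*+\tO(n^{-3/8})$, which is the assertion for $M_0$. Equation \eqref{alpha} with $n'=n$ extends it to all tori of unit volume, and dilation extends it to all volumes. \qed

\subsubsection*{Proof of Theorem 3}

We combine duality with the Efron--Stein inequality, as in del Barrio and Loubes (2019). Let $F=\Psi_n-Q$, and let $F^*$ be its value after $Y_i$ is replaced by an independent copy $Y_i^*$. By weak duality, $\Psi_n$ increases by at least $(2/n)\{\psi(Y_i^*)-\psi(Y_i)\}$. The increase in $Q$ is $(2/n)\{u(Y_i^*)-u(Y_i)\}+O(n^{-2}r^{-1})$. Thus, with high probability,
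\begin{align*}
(F-F^*)_+\lesssim n^{-1}\{|w(Y_i)|+|w(Y_i^*)|+h^2\}.
\end{align*}
The same argument applies to $X_i$, with $-\varphi$ and $-u$ in place of $\psi$ and $u$. On the event of Lemma 2, $\int w^2\,d(\mu+\nu)\le4\int w^2\,dm+\tO(h^4)$. The Efron--Stein inequality bounds $\operatorname{var}F$ by the sum of the terms $E(F-F^*)_+^2$, so
\begin{align*}
\operatorname{var}(nF)\lesssim n\tau^2=r^{4-d},
\end{align*}
which tends to zero polynomially.

The diagonal terms of the double sum $nQ$ have variance $O(n^{-1}r^{-2})$. The other terms form a degenerate $U$-statistic, whose $L_2$ norm is at most a constant times the $L_2(m\otimes m)$ norm of its kernel. By Weyl's law, $\sum_j\lambda_j^{-2}<\infty$. We may therefore truncate the eigenexpansion of $\Gamma$ at a large fixed index, with an error that is small uniformly in $n$. The multivariate central limit theorem now shows that $n(Q-EQ)$ converges weakly to $k\sum_j(\xi_j^2-1)/\lambda_j$. Finally, $nE\Psi_n-c_n\to0$ by Theorems 1 and 2. \qed

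\subsubsection*{Proof of Lemma 1}

Suppose that $H/\{\delta\log(1/\delta)\}\to\infty$ along a sequence of counterexamples. Then $\delta\to0$. Since $W_2(\mu,\nu)\le2\delta$, any Hausdorff limit of the sets $\mathcal{C}$ contains the diagonal. It is also cyclically monotone for the cost $\dist^2$. Comparing one of its pairs $(x,y)$ with $(z,z)$, for a midpoint $z$, gives $\dist(x,y)^2\le\dist(x,y)^2/2$. Hence $H\to0$.

\medskip\noindent\textbf{Step 1: The averaged displacement is small.} Let $H^2\le s\le1$ and $\zeta=p_s(\cdot,z)$. Then $-\cL P_s\varphi(z)=\int\nabla\zeta\cdot\nabla\varphi\,dm$. Couple $x'\sim m$ with $(x,y)\sim\pi$ so that $\dist(x,x')\le\delta$. The vector $v(x,y)$ represents a subgradient of $\varphi$ at $x$, and so
\begin{align*}
|\nabla\zeta(x')\cdot\nabla\varphi(x')-\nabla\zeta(x)\cdot v(x,y)|\le C|\nabla\zeta(x')|\,\omega_{2\delta}(x')+CH\delta\sup_{B(x',2\delta)}(|\nabla\zeta|+|\nabla^2\zeta|).
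\end{align*}
Cover $M$ by balls of radius $s^{1/2}$ with bounded overlap. By \eqref{heat} and \eqref{osc}, the integral of the right side is at most $C\delta s^{-1/2}$. With \eqref{taylor}, this gives $\|\cL P_s\varphi\|_\infty\le C(\delta s^{-1/2}+H^2/s)$. For $s\ge1$, the norm is at most its value at $s=1$.

Put $s_0=(LH)^2$ for a constant $L\ge1$. Since $\nabla P_{2s_0}\varphi=-2\int_{s_0}^\infty\nabla P_s\cL P_s\varphi\,ds$, \eqref{smooth} gives
\begin{align*}
\|\nabla P_{2s_0}\varphi\|_\infty\le C\delta\log(1/\delta)+CH/L.
\end{align*}
Fix $L$ so large that this is eventually at most $H/2$. By \eqref{smooth} again,
\begin{align}
|\varphi(x)-\varphi(x_0)|\le\tfrac12H\dist(x,x_0)+CLH^2\qquad\text{for all }x,x_0. \label{half}
\end{align}

\medskip\noindent\textbf{Step 2: Rescaling.} Choose $(x_0,y_0)\in\mathcal{C}$ at distance $H$, and magnify normal coordinates at $x_0$ by $1/H$. Along a subsequence, the rescaled sets $\mathcal{C}$ converge locally to a cyclically monotone set $\mathcal{C}_\infty\subset\mathbb{R}^d\times\mathbb{R}^d$. On this set $|y-x|\le1$, and it contains a pair $(0,e)$ with $|e|=1$. The rescaled measures $\pi/\{\rho(x_0)H^d\}$ converge vaguely, along a further subsequence, to a measure supported in $\mathcal{C}_\infty$. Both its marginals are Lebesgue measure, because $\delta/H\to0$ and the rescaled displacements are bounded.

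By Rockafellar's theorem, $\mathcal{C}_\infty\subset\partial\Phi$ for a finite convex function $\Phi$ on $\mathbb{R}^d$. Almost every $y$ belongs to at most one set $\partial\Phi(x)$, so the marginal conditions imply $|\partial\Phi(B)|=|B|$ for all Borel $B$. Thus $\Phi$ is quadratic. Since $\nabla\Phi(x)-x$ is bounded, $\nabla\Phi(x)=x+e$.

It follows that $\nabla\varphi/H\to e$ locally uniformly in the rescaled coordinates, at points of differentiability. Hence $\{\varphi-\varphi(x_0)\}/H^2$ converges to $e\cdot x$. By \eqref{half}, $e\cdot x\le|x|/2+CL$ for all $x\in\mathbb{R}^d$, which is impossible. \qed

\subsubsection*{Proof of Lemma 2}

The bounds on $W_\infty$ and $H$ follow from Section S1 and Lemma 1. By \eqref{heat}, both the supremum and the second moment of $p_s(x,Y_1)$ are at most $Cs^{-d/2}$. Apply Bernstein's inequality on a fine grid of points $x$ and dyadic times $s$, and use that $P_s$ contracts the supremum norm. With high probability,
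\begin{align}
\|P_s(\nu-\mu)\|_\infty\lesssim n^{-1/2}s^{-d/4},\qquad h^2\le s\le1. \label{bern}
\end{align}
Since $u=\int_t^\infty P_{s/2}P_{s/2}(\nu-\mu)\,ds$, the bounds on $b$ and $\nabla^2u$ follow from \eqref{smooth}. It remains to bound $w$.

\medskip\noindent\textbf{Case 1: One sample.} Here $v=\nabla\varphi$ almost everywhere. Let $s_0=\max\{H,W_\infty(\nu,m),h\}^2$. By \eqref{taylor}, $\|\cL P_s\varphi+P_s(\nu-m)\|_\infty\le CH^2/s$ for $s_0\le s\le1$. This function has mean zero, so its norm is at most $CH^2e^{-s/C}$ for $s\ge1$. Integrating from $s_0$ to infinity and using \eqref{smooth}, we obtain
\begin{align*}
\varphi=P_{s_0}\varphi+\tO(h^2)=u+\int_{s_0}^tP_s(\nu-m)\,ds+\tO(h^2).
\end{align*}
By \eqref{bern}, $\|w\|_\infty\lesssim n^{-1/2}t^{1-d/4}=\tau$.

\medskip\noindent\textbf{Case 2: Two samples.} We use leave-one-out potentials, which are known as marginal prices in the theory of assignment markets (Leonard, 1983). Let $c=\dist^2/2$, and let $\varsigma$ be an optimal permutation. Let $C_{ij}$ be the smallest total cost of matching the two samples after deleting $X_i$ and $Y_j$. Define
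\begin{align*}
\varphi_i(x)=\max_j\{-C_{ij}-c(x,Y_j)\}+\text{constant},\qquad\int\varphi_i\,dm=0.
\end{align*}
This function does not depend on $X_i$. To see that it is a potential, we must show that the maximum at $x=X_l$ is attained at $j=\varsigma(l)$.

For $l=i$, this is the optimality of $\varsigma$. For $l\ne i$, the number $\min_j\{C_{ij}+c(X_l,Y_j)\}$ is the optimal cost when $X_i$ is replaced by a second copy of $X_l$. Let $\varsigma'$ be optimal for that problem. After exchanging the partners of the two copies if necessary, $i$ and $l$ lie in different cycles of $\varsigma^{-1}\varsigma'$. The cycle of $l$ involves only original points, so replacing $\varsigma'$ by $\varsigma$ on it does not increase the cost. We may thus assume that $\varsigma'(l)=\varsigma(l)$. The optimal cost is then at least $C_{i\varsigma(l)}+c(X_l,Y_{\varsigma(l)})$, as required.

By independence, $\varphi_i$ is almost surely differentiable at $X_i$, with $\nabla\varphi_i(X_i)=v(X_i,Y_{\varsigma(i)})$. In particular, $\varsigma$ is unique.

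Moving $X_i$ to $x$ changes the optimal total cost by $\varphi_i(X_i)-\varphi_i(x)$. By weak duality, this change is at least $\varphi(X_i)-\varphi(x)$. Thus the mean-zero function $\varphi_i-\varphi$ is maximized at $X_i$, and its $L_1(m)$ norm is at most twice its value there. Since $E\varphi_i(X_i)=0$,
\begin{align}
\frac1n\sum_{i=1}^nE\|\varphi_i-\varphi\|_{L_1(m)}\le-2E\int\varphi\,d(\mu-m)\lesssim h^2. \label{loo}
\end{align}

Fix $z$, put $\zeta=\Gamma(\cdot,z)$, and define
\begin{align*}
D&=u(z)-P_t\varphi(z),\\
D_i&=u(z)+\zeta(X_i)/n-P_t\varphi_i(z),\\
\eta_i&=\nabla\zeta(X_i)\cdot\nabla\varphi_i(X_i)-P_t\varphi_i(z).
\end{align*}
The variable $D_i$ does not depend on $X_i$. Because $-\cL\zeta=p_t(\cdot,z)-1$, integration by parts shows that $\eta_i$ has mean zero given all observations other than $X_i$. Hence $E\eta_iD_i=0$.

By \eqref{green} and Taylor expansion, with high probability,
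\begin{align*}
u(z)=\frac1n\sum_{i=1}^n\{\zeta(Y_{\varsigma(i)})-\zeta(X_i)\}=\frac1n\sum_{i=1}^n\nabla\zeta(X_i)\cdot\nabla\varphi_i(X_i)+\tO(h^2r^{-2}).
\end{align*}
Using $p_t\le Cr^{-2}$ and \eqref{loo}, and writing $\bar\eta$ for the average of the $\eta_i$, we obtain
\begin{align*}
E|D-\bar\eta|\lesssim h^2r^{-2},\qquad\frac1n\sum_{i=1}^nE|D-D_i|\lesssim h^2r^{-2}.
\end{align*}
Lemma 1 applies to every $\varphi_i$, so $|D|$ and all $|\eta_i|$ are $\tO(h/r)$ with high probability. Therefore
\begin{align*}
ED^2=E\{D(D-\bar\eta)\}+\frac1n\sum_{i=1}^nE\{\eta_i(D-D_i)\}\lesssim h^3r^{-3}\lesssim h^2r^2,
\end{align*}
where the last step uses $h\le Cr^5$. Finally, $w(z)=\varphi(z)-P_t\varphi(z)-D$, and $\|\varphi-P_t\varphi\|_\infty\lesssim hr=\tau$ with high probability. \qed

\subsubsection*{Proof of Lemma 3}

On the event of Lemma 2, Taylor expansion of $u$ gives, whenever $\dist(x,y)\lesssim h$,
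\begin{align}
|v(x,y)-b(x)|^2=\dist(x,y)^2-2\{u(y)-u(x)\}+|b(x)|^2+\tO(h^2\sigma). \label{square}
\end{align}
The function $|b|^2$ is $\tO(h\sigma)$-Lipschitz, so its integrals against $\mu$ and $m$ differ by $\tO(h^2\sigma)$. Integrating \eqref{square} against $\pi$ gives $\cE=\Psi_n-2Q+\int|b|^2\,dm+\tO(h^2\sigma)$. The integral of each normalized non-constant eigenfunction against $\nu-\mu$ has mean zero and variance $k/n$. Hence $EQ=kZ(t)/n$ and $E\int|b|^2\,dm=kZ(2t)/n$. \qed

\subsubsection*{Proof of Lemma 4}

By \eqref{square} and the definition of $J$,
\begin{align*}
\tfrac12|v(x,y)-b(x)|^2=J(x,y)+g(y)-f(x)+\tO(h^2\sigma)
\end{align*}
on the supports of $\pi$ and $\tilde\pi$. Multiply by $\chi_z(x)$ and integrate against $\tilde\pi-\pi$. The function $J$ vanishes on $\supp\pi$, and $\chi_z$ has bounded integrals against $\mu$ and $\tilde\mu$. Writing $\chi_z(x)g(y)=\chi_z(y)g(y)+\{\chi_z(x)-\chi_z(y)\}g(y)$ gives \eqref{compare}. \qed

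\end{document}
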